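# A countable group is slender if and only if it is torsion-free and does not contain ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every homomorphism from a completely metrizable group, or from the Hawaiian earring group, to a countable torsion-free group not containing $\mathbb Q$ has open kernel. This proves the conjecture of Conner, Herfort, Kent and Pavešić that five notions of slenderness agree for countable groups. It follows from a structure theorem for countable groups in which all recursive systems of equations are solvable. That theorem also shows that finitely generated quotients of nonprincipal ultraproducts over $\mathbb N$ are finite, answering questions of Bergman and Corson.

## 1. Introduction

Let $\mathbb H$ be the fundamental group of the Hawaiian earring. It is the group of reduced countable words in letters $p_1,p_2,\dots$ in which each letter occurs finitely often. Let $\mathbb H^n$ be the subgroup of words in the letters $p_i$ with $i>n$. A group $\Gamma$ is

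- *n-slender* if every homomorphism $\mathbb H\to\Gamma$ kills some $\mathbb H^n$;
- *cm-slender* (*lcH-slender*) if every homomorphism from a completely metrizable (locally compact Hausdorff) group to $\Gamma$ has open kernel;
- *inverse limit slender* if every homomorphism to $\Gamma$ from the limit of an inverse sequence of groups and surjections factors through a term of the sequence;
- *slender* if every homomorphism $\mathbb Z^{\mathbb N}\to\Gamma$ factors through a finite subproduct.

### Previous results

Sąsiada [Sa] proved that a countable abelian group is slender exactly when it is torsion-free and does not contain $\mathbb Q$. Corson and Varghese [CV] proved that a group is lcH-slender exactly when it is torsion-free and contains neither $\mathbb Q$ nor any group of $p$-adic integers. They remarked that such a characterization of n-slender and cm-slender groups was "apparently beyond reach".

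Conner, Herfort, Kent and Pavešić [CHKP] showed that
$$\text{n-slender or cm-slender}\Rightarrow\text{inverse limit slender}\Rightarrow\text{slender}\Rightarrow\text{lcH-slender}.\tag{1.1}$$
They conjectured that all five notions coincide for countable groups [CHKP, Conjecture 1].

Until now, n- and cm-slenderness were known only under additional hypotheses. The known cases include free groups [Hi, Du], as well as torsion-free hyperbolic groups, Baumslag–Solitar groups and countable torsion-free groups with finite roots [CC]. See [BC] for acylindrically hyperbolic targets. Most recently, Conner, Corson and Kent [CCK] treated torsion-free groups of size less than $2^{\aleph_0}$ that are residually of finite exponent.

### New results

**Theorem A.** *For a countable group $\Gamma$, each of the five slenderness properties holds if and only if $\Gamma$ is torsion-free and has no subgroup isomorphic to $\mathbb Q$.*

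A *polynomial* over a group $K$ is an element of $K*F(z_1,\dots,z_l)$. It defines a function $K^l\to K$. A *polynomial map* is a tuple of polynomials. Call $K$ **limit-closed** if, for every sequence of polynomial maps $u_n:K^{k_{n+1}}\to K^{k_n}$, the system
$$x_n=u_n(x_{n+1})\qquad(n\ge1)$$
has a solution in $K$. This is a several-variable version of the Higman-completeness of Herfort and Hojka [HH]. It passes to quotients.

A normal subgroup $N$ of $G$ is *$G$-hyperabelian* if it has an ascending, possibly transfinite, series of normal subgroups of $G$ with abelian factors. Equivalently, whenever $P<X\le N$ are normal in $G$, the group $X/P$ contains a nontrivial abelian normal subgroup of $G/P$. It suffices to check this for $X=N$. When $N=G$ we say *hyperabelian*.

**Theorem B.** *Let $K$ be a countable limit-closed group, and let $K_0$ be the intersection of its subgroups of finite index.*

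1. *$K_0$ is $K$-hyperabelian, and $K/K_0$ is locally finite.*
2. *If $K$ is nontrivial and torsion-free, then $K$ contains $\mathbb Q$.*

**Corollary C.** *Let $\varphi$ be a homomorphism from a completely metrizable or locally compact Hausdorff group $G$ to a countable group. Then some open normal subgroup of $G$ has hyperabelian-by-(locally finite) image. If $\varphi(G)$ is infinite and simple, then $\ker\varphi$ is open.*

**Corollary D.** *Let $G$ be a nonprincipal ultraproduct of groups over $\mathbb N$, a compact Hausdorff group, or the fundamental group of Griffiths' space. Then every finitely generated abstract quotient of $G$ is finite. Moreover, the finitary symmetric group on $\mathbb N$ is not a quotient of $G$.*

Bergman [Be] asked whether an infinite finitely generated Burnside group, or the finitary symmetric group on an infinite set, can be a quotient of such an ultraproduct. Corollary D answers the first question negatively, and also the second when the set is countable. Since infinite Burnside groups exist, it answers Corson's question [Co, Question (B)] whether some group of finite exponent fails to be such a quotient. Grigorchuk's group was excluded in [CCK]. For compact $G$, the finiteness assertion is a theorem of Nikolov and Segal [NS]. Our proof does not use the classification of finite simple groups.

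### Method

The starting point is the limit word of Bogopolski and Zastrow [BZ, §9], a construction with roots in Higman's paper [Hi]. They insert commutators recursively into a word, so that the limit satisfies infinitely many equations once finite words are killed. In this way they embed $\mathbb Q$ in the Griffiths group.

We allow arbitrary recursive insertions in several variables. In §3 we insert commutators that vanish when another unknown takes a prescribed value. This lets the system test the values of its own unknowns, and it excludes infinite nonabelian chief factors. Sections 4 and 5 deduce Theorem B(1), and §6 finds $\mathbb Q$.

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. The normal closure of $X$ in $G$ is $\langle X^G\rangle$. Modules are right modules.

## 2. Limit words

**Lemma 2.1.** *Let $\Gamma$ be countable.*

*(a) For any $\varphi:\mathbb H\to\Gamma$, the groups $\varphi(\mathbb H^n)$ are eventually equal to one group $K$, and $K$ is limit-closed.*

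*(b) Let $G$ be completely metrizable or locally compact Hausdorff. For any $\varphi:G\to\Gamma$, all sufficiently small identity neighbourhoods have the same image $K$. This image is a limit-closed normal subgroup of $\varphi(G)$.*

*Proof.* The stabilization statements are [CaC, Theorem 4.4] and [CC, Proposition 3.5]. Let polynomial maps $u_n$ over $K$ be given.

(a) Suppose the images are stable from $n_0$ on. Lift the coefficients of $u_n$ to $\mathbb H^{n_0+n}$, obtaining $\tilde u_n$. Substitute $\tilde u_{n+1}$ into $\tilde u_n$, then $\tilde u_{n+2}$ into the result, and so on. The coefficients inserted at all stages, in their natural order, form a tuple $X_n$ of countable words.

A given letter appears in only finitely many of the $\tilde u_m$, and each of these is inserted finitely often. So $X_n$ represents a tuple in $\mathbb H^{n_0+n}$, and $X_n=\tilde u_n(X_{n+1})$. Now apply $\varphi$.

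(b) Let $V$ be a neighbourhood at which the image has stabilized. Using neighbourhoods $U$ with $UU^{-1}\subseteq V$ or $U^g\subseteq V$, we see that $K$ is a normal subgroup of $\varphi(G)$. Elements of $K$ have lifts arbitrarily close to $1$.

In the metrizable case, let $V$ contain the closed $\varepsilon$-ball about $1$ for a complete metric. Choose the lifts $\tilde u_n$ successively so that, for all $j\le n$, the tuples $\tilde u_j\circ\dots\circ\tilde u_n(1)$ and $\tilde u_j\circ\dots\circ\tilde u_{n-1}(1)$ are within $2^{-n}\varepsilon$ in every coordinate. The limits $X_j\in V^{k_j}$ satisfy $X_j=\tilde u_j(X_{j+1})$.

In the locally compact case, choose lifts and compact neighbourhoods $V_n\subseteq V$ with $\tilde u_n(V_{n+1}^{k_{n+1}})\subseteq V_n^{k_n}$. The resulting inverse limit is nonempty by compactness. ∎

**From here to the end of §6, $K$ is a countable limit-closed group.**

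An *acyclic system* has countably many unknowns and one equation $v=w_v$ for each unknown $v$. Here $w_v$ is a polynomial over $K$ in the unknowns, and the relation "$v'$ occurs in $w_v$" has no directed cycle.

**Lemma 2.2.** *Every acyclic system has a solution in $K$.*

*Proof.* Exhaust the unknowns by finite sets $\varnothing=\mathcal V_0\subseteq\mathcal V_1\subseteq\cdots$ such that $w_v$ involves only $\mathcal V_{n+1}$ when $v\in\mathcal V_n$. Let $x_n$ be the tuple of unknowns in $\mathcal V_n\setminus\mathcal V_{n-1}$.

By acyclicity, for each value of $x_{n+1}$ the equations indexed by $\mathcal V_n$ have a unique solution, which is polynomial in $x_{n+1}$. In particular they give $x_n=u_n(x_{n+1})$. By induction on $n$, a solution of this recursion satisfies all equations indexed by $\mathcal V_n$. ∎

A *refinement* of a polynomial $F$ is a polynomial $F\circ u$, where $u$ is a polynomial map. The *image* of a polynomial means its set of values on tuples from $K$.

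**Lemma 2.3.** *For any nonempty set $\mathcal D$ of polynomials over $K$, there are $F\in\mathcal D$ and $g\in K$ such that every refinement of $F$ in $\mathcal D$ has $g$ in its image. In particular, this $F$ does not have two refinements in $\mathcal D$ with disjoint images.*

*Proof.* Otherwise, enumerate $K$ and choose successive refinements in $\mathcal D$, the $n$th of which omits the $n$th element. This gives a recursion with no solution. ∎

Call an abelian group $W$ *slim* if it is torsion-free and $\bigcap_{q\ge1}qW=0$. Equivalently, it is torsion-free and does not contain $\mathbb Q$.

**Lemma 2.4.** *Let $\theta$ be a non-nilpotent endomorphism of a countable slim group $W$. There are $c_n\in W$ and positive multiples $k_n$ of $n!$ such that the system $x_n=c_n+k_n\theta(x_{n+1})$ has no solution in $W$.*

*Proof.* Enumerate $W$ as $w_1,w_2,\dots$. The first $n-1$ equations give $x_1=a+k\theta^{n-1}(x_n)$ with $k\neq0$. Choose $c_n$ so that $a+k\theta^{n-1}(c_n)-w_n\ne0$. Then choose $k_n$ so that this element is not in $k_nW$. This forces $x_1\ne w_n$. ∎

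## 3. Nonabelian chief factors

The following argument is an infinite form of polynomial interpolation in simple groups; compare [MR].

**Proposition 3.1.** *Every nonabelian chief factor of $K$ is finite.*

*Proof.* Suppose not. After factoring out the centralizer of the chief factor, we have an infinite minimal normal subgroup $M=M'$ with $C_K(M)=1$.

For $s\in M\setminus\{1\}$ and $t\in M$, fix a product $p_{s,t}(z)$ of $K$-conjugates of $z^{\pm1}$ with $p_{s,t}(s)=t$. A *polynomial set* is a subset of $M$ of the form $u(M^l)$, where $u$ is a polynomial over $K$. Enumerate $K$ as $e_1,e_2,\dots$.

**Step 1.** *There are $d\in M\setminus\{1\}$ and a one-variable polynomial $f$ with $f(1)=1$ and $f(d)=d$ such that*
$$d\in f(S)\quad\text{for every polynomial set }S\text{ on which }f\text{ is nonconstant.}\tag{3.1}$$

Let $\mathcal D$ consist of the polynomials that have image in $M$ and are nonconstant on tuples from $M$. It contains $[a,z]$ for $a\in M\setminus\{1\}$. Take $F$, in $k$ variables, and $g$ from Lemma 2.3.

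Suppose $u$ is a polynomial map with $u(M^l)\subseteq M^k$, and $F\circ u$ takes different values at two points of $M^l$. Since $M$ is perfect, there is a polynomial $Q=\prod_i[a_i,z_i]$, with $a_i\in M$, whose values include all coordinates of these two points. The image of $Q$ lies in $M$. Using disjoint variables in the copies of $Q$, we have $F\circ u\circ(Q,\dots,Q)\in\mathcal D$. Hence $g\in F(u(M^l))$.

Start at a point of $M^k$ where $F\ne g$, and change one coordinate at a time until the value of $F$ changes. This gives $c\in M^k$ with $F(c)\ne g$ and an index $i$ such that
$$f_0(s)=F(c)^{-1}F(c_1,\dots,c_is,\dots,c_k)$$
is nonconstant on $M$. By the previous paragraph, (3.1) holds for $f_0$ with $d=F(c)^{-1}g$. In particular $f_0(s_0)=d$ for some $s_0\in M$. Put $f=f_0\circ p_{d,s_0}$.

**Step 2: tests.** Fix a finite set $A\subseteq K$. Since $M$ is infinite, we can choose $t\in M$ with $At\cap A=\varnothing$. Put $h(y)=f(d\,f(y)^{-1})$. Call a pair $(x,y)$ *good* if

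- (i) $x\notin A$ and $h(y)=1$, or
- (ii) $xt\notin A$ and $f(y)=1$.

For every $x\in K$, one of $(x,d)$ and $(x,1)$ is good. In case (ii) we have $h(y)=d$. Hence
$$(x,y)\text{ good}\ \Longrightarrow\ x\cdot p_{d,t}(h(y))\in\{x,xt\}\setminus A.\tag{3.2}$$

Let $\mathcal M$ be the normal closure of $M$ in $K*\langle x\rangle$.

*Claim. If $q\in\mathcal M$ and $(e,q(e))$ is good, there are $q_1,\dots,q_r\in\mathcal M$ such that $f(q_j(e))=1$ for all $j$, and such that $(x,q(x))$ is good whenever $f(q_j(x))=1$ for all $j$.*

Take $q_1=d\,f(q)^{-1}$ in case (i), and $q_1=q$ in case (ii). It remains to exclude finitely many values $x=e'\ne e$, namely those in $A$ or in $At^{-1}$ respectively. For each such $e'$, use $C_K(M)=1$ to choose $a\in M$ with $s=(a^e)^{-1}a^{e'}\neq1$. Add the polynomial $p_{s,d}((a^e)^{-1}a^x)$ to the list. It equals $1$ at $e$ and $d$ at $e'$. This proves the claim.

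**Step 3: a recursion that always produces a good pair.** A *rich box* is a Cartesian product of polynomial sets, each containing $1$ and $d$.

We construct integers $k_1=1,k_2,\dots$, tuples $c_n\in M^{k_n}$, and polynomial maps $u_n:K\times K^{k_{n+1}}\to K^{k_n}$. Write
$$F_1(x,z)=z,\qquad F_{n+1}(x,z)=F_n(x,u_n(x,z)).$$
We require the following.

- (a) The pair $(e_n,F_n(e_n,c_n))$ is good.
- (b) As polynomial identities, $u_n(e_n,z)=c_n$ and $u_n(x,1)=c_n$.
- (c) For each $x\in K$, either $(x,F_n(x,c_n))$ is good, or $u_n(x,\cdot)$ maps every rich box onto a rich box.

Suppose $u_1,\dots,u_{m-1}$ have been constructed, and put $e=e_m$. Apply $u_{m-1}(e,\cdot),\dots,u_1(e,\cdot)$ successively to the rich box $M^{k_m}$.

If the second alternative in (c) holds at $e$ for all $n<m$, then $F_m(e,M^{k_m})$ contains $1$ and $d$. So we can choose $c_m$ satisfying (a). Otherwise let $n<m$ be the largest index at which it fails. The image of $M^{k_m}$ in $M^{k_{n+1}}$ is a rich box, so some $c_m$ maps to the tuple $1$. Then $F_m(e,c_m)=F_n(e,c_n)$, and (a) holds by (c).

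By (b), the polynomial $q(x)=F_m(x,c_m)$ lies in $\mathcal M$. Take $q_1,\dots,q_r$ from the claim. Write $q_j=\prod_i a_i^{w_i(x)}$, with $a_i\in M$ and $w_i\in K*\langle x\rangle$, and set
$$\tilde q_j(x,z)=\prod_i p_{d,a_i}(z)^{w_i(x)}\,\big(p_{d,a_i}(z)^{-1}a_i\big)^{w_i(e)}.$$
Then
$$\tilde q_j(x,1)=q_j(e),\qquad \tilde q_j(x,d)=q_j(x),\qquad \tilde q_j(e,z)=q_j(e).$$
Put $T(x,z_1,\dots,z_r)=\prod_j f(\tilde q_j(x,z_j))$, so that $T(x,1)=T(e,z)=1$. For each coordinate $c$ of $c_m$, define the corresponding coordinate of $u_m$ to be
$$c\cdot p_{d,c^{-1}}(T(x,z))\cdot T(x,z'),\tag{3.3}$$
using new $r$-tuples of variables $z,z'$ for each coordinate. Then (b) holds.

To check (c), fix $x\in K$ such that $(x,q(x))$ is not good. Then $f(q_j(x))\ne1$ for some $j$. If a polynomial set $S$ contains $1$ and $d$, then $\tilde q_j(x,S)$ is a polynomial set on which $f$ is nonconstant. By (3.1), $T(x,\cdot)$ takes both values $1$ and $d$ on every rich box. Therefore so does (3.3). The coordinates of $u_m$ use disjoint variables, so (c) follows.

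Now consider the equations
$$y_n=u_n(x,y_{n+1})\quad(n\ge1),\qquad x'=x\cdot p_{d,t}(h(y_1)).\tag{3.4}$$
In any solution, $x=e_n$ for some $n$. Then $y_n=c_n$, so $(x,y_1)$ is good. By (3.2), $x'\in\{x,xt\}\setminus A$.

**Step 4: the contradiction.** Put $\Theta_1=\{1\}$. Recursively put $A_i=e_i\Theta_i^{-1}$, choose $t_i\in M$ with $A_it_i\cap A_i=\varnothing$, and put $\Theta_{i+1}=\{1,t_i\}\Theta_i$.

For each $i$, take the system (3.4) for $(A_i,t_i)$, with $x=x_{i+1}$, $x'=x_i$, and its own unknowns $y_n$. The union of these systems is acyclic, so it has a solution. In that solution $x_1\in x_i\Theta_i$ and $x_i\notin e_i\Theta_i^{-1}$. Thus $x_1\ne e_i$ for every $i$, which is impossible. ∎

**Corollary 3.2.** *If $X\subseteq K_0$ is finite and $B=\langle X^K\rangle\neq1$, then $B\ne B'$. In particular, $d\notin\langle d^K\rangle'$ for every $d\in K_0\setminus\{1\}$.*

*Proof.* By Zorn's lemma, $K$ has a chief factor $B/P$. If $B=B'$, this factor is nonabelian and hence finite. Its centralizer then has finite index, so it contains $K_0\supseteq B$. This is a contradiction. ∎

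## 4. Descending chains of finitely generated subgroups

For a nonempty countable compact Hausdorff space $X$, let $\operatorname{rk}X$ be the largest ordinal $\alpha$ for which the Cantor–Bendixson derivative $X^{(\alpha)}$ is nonempty. It is zero exactly when $X$ is finite. Rank does not increase on passing to closed subspaces or continuous Hausdorff images. The rank of a finite Cartesian product is the natural (Hessenberg) sum of the ranks.

For such subsets $X,Y$ of a Hausdorff group, we also have
$$\operatorname{rk}(XY)\ge\operatorname{rk}Y+\operatorname{rk}X.\tag{4.1}$$
Indeed, fix $y\in Y^{(\beta)}$. Then $Xy\subseteq(XY)^{(\beta)}$, and so $X^{(\alpha)}y\subseteq(XY)^{(\beta+\alpha)}$.

**Proposition 4.1.** *Let $B_0\ge B_1\ge\cdots$ be normal subgroups of $K$ with trivial intersection. Let $G_0\ge G_1\ge\cdots$ be finitely generated subgroups with $G_j\le B_j$. Then some $G_j$ is nilpotent.*

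*Proof.* Suppose not. Give $K$ the Hausdorff group topology in which the $B_j$ form a basis at $1$. Let $H_j$ be the closure of $G_j$. Let $Z_j$ be the $j$th term of the upper central series of $H_j$; it is closed.

The image of $G_j$ in $H_j/Z_j$ is infinite. Otherwise $H_j/Z_j$ is finite, so the nilpotent group $Z_j$ is open in $H_j$ and contains some $G_m$.

Let $A_j$ be a generating set of $G_j$, of finite size $n_j$. Put
$$Q_j=\prod_{a\in A_j}\ \prod_{i=0}^{n_j}[a,z_{a,i}].$$
Choose a finite set $C_j\subseteq G_j$ containing more than $j^{\,n_0\cdots n_{j-1}}$ elements that are distinct modulo $Z_j$.

Consider the tree whose root is at level $j$ and in which each vertex at level $i$ has one child for each variable of $Q_i$. Label each vertex $v$ at level $i$ by some $c_v\in C_i$, and impose the equation
$$x_v=c_v\,Q_i(x_{v'}:v'\text{ a child of }v).$$
This system has a solution by Lemma 2.2. In any solution, the unknowns at level $m$ lie in $B_m$. So the value at the root, modulo $B_m$, is determined by finitely many labels and is represented by an element of $G_j$.

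The root value is therefore unique, lies in $H_j$, and depends continuously on the labelling. Let $Y_j$ be the set of root values over all labellings. It is compact and countable, and
$$Y_j=C_j\,Q_j(Y_{j+1},\dots,Y_{j+1}).\tag{4.2}$$

Let $\bar Y_j$ be the image of $Y_j$ in $H_j/Z_j$. For $a\in A_j$, let $X_a$ be the image of $\{[a,y]:y\in Y_{j+1}\}$ in $H_j/Z_j$.

Suppose $y,y'\in H_{j+1}$ satisfy $[a,y]\equiv[a,y']\pmod{Z_j}$ for all $a\in A_j$. By density, $y'y^{-1}$ is central in $H_j/Z_j$. Hence $y'y^{-1}\in Z_{j+1}$. It follows that $\bar Y_{j+1}$ is a continuous image of a closed subset of $\prod_aX_a$.

In particular $|\bar Y_{j+1}|\le|\bar Y_j|^{n_j}$. By the choice of the sets $C_m$, every $\bar Y_j$ is infinite. So $\sigma=\max_a\operatorname{rk}X_a$ is positive. Write $\sigma=\omega^\gamma k+\delta$, with $1\le k<\omega$ and $\delta<\omega^\gamma$. The product formula, (4.1) and (4.2) give
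$$\operatorname{rk}\bar Y_{j+1}<\omega^\gamma(kn_j+1)\le\sigma\cdot(n_j+1)\le\operatorname{rk}\bar Y_j.$$
This is an infinite descending sequence of ordinals, a contradiction. ∎

**Corollary 4.2.** *$K/K_0$ is locally finite.*

*Proof.* We may assume $K_0=1$. Suppose $g\in K$ has infinite order. Let $\mathcal D$ consist of the one-variable polynomials $F$ for which there are integers $\alpha$ and $\beta\ne0$ with $F(g^j)=g^{\alpha+\beta j}$ for all $j$.

For $F\in\mathcal D$, choose a normal subgroup of finite index $e$ that separates $F(1)$ from $F(g)$. Then $F(z^e)$ and $F(gz^e)$ lie in $\mathcal D$ and have disjoint images. This contradicts Lemma 2.3, so $K$ is periodic. (This step is the argument of [CCK].)

Take a descending sequence of finite-index normal subgroups $B_j$ with trivial intersection. If $G\le K$ were infinite and finitely generated, the groups $G\cap B_j$ would be infinite, finitely generated and periodic. None of them would be nilpotent, contradicting Proposition 4.1. ∎

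**Corollary 4.3.** *There is no infinite sequence of nontrivial finitely generated subgroups $G_j\le K_0$ with $G_{j+1}\le G_j'$.*

*Proof.* Put $B_j=\langle G_j^K\rangle$ and $B=\bigcap_j B_j$. By Corollary 3.2, $B_{j+1}\le B_j'<B_j$. So every $G_j$ has nontrivial image in $K/B$, and hence none of these images is solvable. This contradicts Proposition 4.1 in $K/B$. ∎

## 5. From locally hyperabelian to hyperabelian

For a nilpotent group $E$ of class at most $2$, write $V(E)=Z(E)\oplus E/Z(E)$. We need three general lemmas. The first is standard.

**Lemma 5.1.** *If $N$ is $G$-hyperabelian, there is a subgroup $E\le N$, normal in $G$ and of class at most $2$, such that $C_N(E)=Z(E)$ and $C_N(V(E))=E$.*

*Proof.* Let $A$ be maximal among the abelian normal subgroups of $G$ contained in $N$. Let $E/A$ be maximal among the abelian normal subgroups of $G/A$ contained in $C_N(A)/A$. Then $E$ has class at most $2$, and $Z(E)=A$.

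If $C_N(E)>A$, choose $X\trianglelefteq G$ with $A<X\le C_N(E)$ and $X/A$ abelian. Maximality of $E$ gives $X\le E$, so $X\le A$, a contradiction.

Finally, $C=C_N(V(E))$ induces an abelian group of automorphisms of $E$. Thus $C'\le A$ and $E\le C\le C_N(A)$. Maximality gives $C=E$. ∎

The next proof is a form of Bergelson's PET induction. Let $E$ have class at most $2$. Call $w:E\to E$ *quadratic* if it is a pointwise product of maps $c\mapsto\alpha(c)^{\pm1}$ with $\alpha\in\operatorname{Aut}E$. Such a map is a homomorphism modulo $Z(E)$. Collecting factors shows that, for fixed $a\in E$,
$$w(ac)=w(c)w(a)\gamma(c)\quad\text{for some homomorphism }\gamma:E\to Z(E).\tag{5.1}$$
For $c_1,\dots,c_n\in E$ and $S\subseteq\{1,\dots,n\}$, put $c_S=\prod_{i\in S}c_i$, taken in increasing order.

**Lemma 5.2.** *For each $m$ there is an $n$ with the following property. Let $E$ have class at most $2$, and fix a homomorphism from $E$ to the units of a ring $R$. Let $\phi(c)=\sum_{i=1}^m r_iw_i(c)$, with $r_i\in R$ and $w_i$ quadratic. If $c_1,\dots,c_n\in E$ and $\phi(c_S)=0$ for all nonempty $S$, then $\phi(1)=0$.*

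*Proof.* A *term of type $i$* is a function $c\mapsto r\,w_i(c)\zeta(c)$, where $r\in R$ and $\zeta:E\to Z(E)$ is a homomorphism. We prove the statement for sums with at most $t_i$ terms of type $i$, with $n$ depending only on $(t_m,\dots,t_1)$. We use lexicographic induction on this tuple. The empty sum is trivial.

Let $i$ be the largest type present, and let $r\,w_i\zeta$ be a term of that type. Write $w_i(c_1c)=w_i(c)w_i(c_1)\gamma(c)$, and put
$$\psi(c)=\phi(c)-\phi(c_1c)\,\big(w_i(c_1)\zeta(c_1)\gamma(c)\big)^{-1}.$$
A term $r'w_i\zeta'$ of $\phi$ contributes the single term
$$r'\big(1-\zeta'(c_1)\zeta(c_1)^{-1}\big)w_i(c)\zeta'(c)$$
to $\psi$. This vanishes for the chosen term. By (5.1), a term of type $j<i$ contributes two terms of type $j$, since moving a constant past $w_j(c)$ only introduces a homomorphism to $Z(E)$.

So $\psi$ has at most $t_i-1$ terms of type $i$, and at most $2t_j$ terms of each type $j<i$. Moreover $\psi(1)=\phi(1)$, and $\psi(c_S)=0$ for all nonempty $S\subseteq\{2,\dots,n\}$. Apply the induction hypothesis. ∎

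The third lemma is close to known results on finitary linear groups [MPP]. We include a proof.

**Lemma 5.3.** *Let a hyperabelian group $X$ act on an abelian group $V$, and let $g\in X$ satisfy $|V(g-1)|\le\nu$. Then the image of $\langle g^X\rangle$ in $\operatorname{Aut}V$ is solvable, of derived length bounded in terms of $\nu$.*

*Proof.* First let $Y\neq1$ be a finite solvable group acting faithfully and irreducibly on a finite abelian group $W$. Suppose $Y$ is generated by elements $y$ with $|W(y-1)|\le\nu$. We claim that $|W|\le\nu^4$.

If $W$ is imprimitive, write it as a direct sum of $n>1$ subgroups permuted primitively. Some generator $y$ permutes them nontrivially. A solvable primitive permutation group is affine, so $y$ fixes at most $n/2$ summands and has at most $3n/4$ orbits on them. Thus $|C_W(y)|\le|W|^{3/4}$, which gives the claim.

If $W$ is primitive, take $E\trianglelefteq Y$ from Lemma 5.1. By Clifford's theorem, a nontrivial element of $Z(E)$ fixes no nonzero vector. For a generator $y\ne1$, some element $z$ of the form $y$, $[y,e]$ or $[[y,e],e']$, with $e,e'\in E$, is a nontrivial element of $Z(E)$. It is a product of at most four conjugates of $y^{\pm1}$. Hence $|W|=|W(z-1)|\le\nu^4$.

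We now prove the lemma by induction on $\nu$. Assume $T=V(g-1)\ne0$. Choose a submodule $V_1$ maximal subject to $V_1\cap T=0$. Then $\langle g^X\rangle$ centralizes $V_1$.

Every nonzero submodule of $V/V_1$ meets the finite image of $T$ nontrivially. A smallest such intersection generates an irreducible submodule $V_2/V_1$. The induction hypothesis applies to $V/V_2$. Automorphisms acting trivially on the three factors of $0\le V_1\le V_2\le V$ form a metabelian group. So we may assume that $V$ is irreducible and $X$ acts faithfully. Then $V$ is an $\mathbb F_p$-space for some prime $p$.

Let $Y_0$ be generated by finitely many conjugates of $g$. Both $[V,Y_0]$ and $V/C_V(Y_0)$ are finite, so $Y_0$ is finite, and hence solvable. By the claim, there is $r=r(\nu)$ such that the derived subgroup $Y_0^{(r)}$ acts trivially on every composition factor of $[V,Y_0]$. So $Y_0^{(r)}$ is a $p$-group. Consequently $\langle g^X\rangle^{(r)}$ is a normal $p$-subgroup of $X$.

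If this subgroup is nontrivial, it contains a nontrivial abelian normal subgroup $A$ of $X$. For $1\ne a\in A$, the subgroup $V(a-1)$ is finite, nonzero and $A$-invariant. Thus $C_V(A)\ne0$. Irreducibility gives $C_V(A)=V$, a contradiction. ∎

**Proposition 5.4.** *Let $L\trianglelefteq G\le K$ with $L\le K_0$. If every finitely generated subgroup of $L$ is hyperabelian, then $L$ is $G$-hyperabelian.*

*Proof.* Suppose not. Take $P_0\trianglelefteq G$ with $P_0<L$ such that $L/P_0$ contains no nontrivial abelian normal subgroup of $G/P_0$. Choose $d_1\in L\setminus P_0$, and then $d_{n+1}\in\langle d_n^G\rangle'\setminus P_0$ recursively. Let $P$ be maximal among the normal subgroups of $G$ between $P_0$ and $L$ that contain no $d_n$.

Put $\bar L=L/P$, and call a subgroup of $\bar L$ *invariant* if it is normal in $G/P$. Each nontrivial invariant subgroup contains the images of almost all $d_n$. Hence:

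(∗) *Nontrivial invariant subgroups are nonabelian, and any two of them intersect nontrivially. In particular, each has trivial centralizer in $\bar L$.*

We will twice use the following way of separating images. Let $F$ be a one-variable polynomial over $L$. Let $c_0,c_1\in L$ satisfy $d=F(c_0)^{-1}F(c_1)\notin P$, and put $B_d=\langle d^G\rangle'$. By (∗), $B_d\not\le P$.

(∗∗) *For any $c_i'\in c_iB_d$ and $b_i\in B_d$, the two refinements $F(c_i'[b_i,z])$, $i=0,1$, have disjoint images.*

Indeed, their images lie in the cosets $F(c_i)\langle d^K\rangle'$. These cosets are distinct by Corollary 3.2.

**Step 1.** *$\bar L$ has no minimal nontrivial invariant subgroup.*

Suppose $M/P$ is one. It is perfect. Let $\mathcal D$ consist of the one-variable polynomials over $M$ that induce nonconstant functions on $M/P$. For $F\in\mathcal D$, choose $c_0,c_1\in M$ and $d$ as above.

Then $B_dP=M$, so every element of $M/P$ is represented by a product of commutators $[b,m]$ with $b\in B_d$ and $m\in M$. Multiply $c_i$ by such commutators, one at a time, until the value of $F$ changes modulo $P$. This gives $c_i'\in c_iB_d$ and $b_i\in B_d$ with $F(c_i'[b_i,z])\in\mathcal D$. Now (∗∗) contradicts Lemma 2.3.

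By Step 1 and (∗), every finite subset of $\bar L\setminus\{1\}$ is disjoint from some nontrivial invariant subgroup.

**Step 2: an ideal.** For a finitely generated $H\le\bar L$, let $\mathcal E(H)$ be the set of subgroups of $\bar L$ of class at most $2$ that are normalized by $H$. Let $J$ consist of those $D\in\mathbb Z\bar L$ for which there is a finitely generated $H$ with
$$D\in\mathbb ZH\qquad\text{and}\qquad\sup_{E\in\mathcal E(H)}|V(E)D|<\infty.$$
The condition persists when $H$ is enlarged. So $J$ is a two-sided ideal, invariant under $G$. We claim that the invariant subgroup $\Phi=\bar L\cap(1+J)$ is trivial.

Suppose $1\ne g\in\Phi$, and let $H$ witness $g-1\in J$. Apply Lemmas 5.1 and 5.3 to each finitely generated $X$ with $H\le X\le\bar L$. They show that $\langle g^X\rangle$ has derived length bounded independently of $X$. So $\langle g^{\bar L}\rangle$ is solvable.

Thus the subgroup $\Psi$ generated by the abelian normal subgroups of $\bar L$ contained in $\Phi$ is nontrivial and invariant. Let $m_1,m_2$ each belong to such an abelian normal subgroup, and put $M_i=\langle m_i^{\bar L}\rangle$. By the definition of $J$, the groups $[M_1,m_2]$ and $[M_2,m_1]$ are finite. Choose a nontrivial invariant subgroup $B$ meeting both trivially.

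Then $m_2$ centralizes the normal subgroup $[B,M_1]$, so $[B,M_1,M_2]=1$. Likewise $[B,M_2,M_1]=1$. By the three subgroups lemma, $[M_1,M_2]$ centralizes $B$, so it is trivial by (∗). Hence $\Psi$ is abelian, contradicting (∗). This proves the claim.

**Step 3: a larger ideal.** Let $I\supseteq J$ be maximal among the $G$-invariant two-sided ideals with $\bar L\cap(1+I)=\{1\}$. Then $1\notin I$. We claim that, for every nontrivial invariant $B$,
$$D\notin I\ \Longrightarrow\ (1-b)D\notin I\text{ for some }b\in B.\tag{5.2}$$

The set $I_B=\{D:(1-b)D\in I\text{ for all }b\in B\}$ is a $G$-invariant two-sided ideal containing $I$. If $I_B\ne I$, then $B_1=B\cap(1+I_B)$ is nontrivial, by maximality and (∗). For $x,y\in B_1$, both $(1-x)(1-y)$ and $(1-y)(1-x)$ lie in $I$. So $[x,y]\in1+I$, and $B_1$ is abelian. This contradicts (∗) and proves (5.2).

**Step 4: derivatives.** Let $F$ be a one-variable polynomial over $L$. If $v$ lies in an abelian normal subgroup, then moving all occurrences of $v$ to the right gives
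$$F(cv)=F(c)\cdot\big(vD_F(c)\big).$$
Here the Fox derivative $D_F$ is a fixed signed sum of words in $z$ and the coefficients of $F$. We evaluate it in $\mathbb Z\bar L$. Since $[b,v]=v(1-b)$, computing in $\mathbb Z\bar L\rtimes\bar L$ gives
$$D_{F(c[b,z])}(1)=(1-b)D_F(c).\tag{5.3}$$

Let $\mathcal D$ consist of those $F$ with $D_F(1)\notin I$. It contains $z$. Fix $F\in\mathcal D$, let $H\le\bar L$ be generated by the images of its coefficients, and let $m$ be the number of summands in $D_F$. Take $n$ from Lemma 5.2.

Since $D_F(1)\notin J$, there are $E\in\mathcal E(H)$ and $V\in\{Z(E),E/Z(E)\}$ with $|VD_F(1)|\ge2^n$. Choose $v_1,\dots,v_n\in V$ successively so that $D_F(1)$ kills no nonempty subsum. Let $c_1,\dots,c_n\in E$ represent them. Then $F(c_S)\ne F(1)$ in $\bar L$ for every nonempty $S$.

For $c\in E$, each summand of $D_F(c)$ has the form $\pm h\,w(c)$, with $h\in H$ and $w$ quadratic. Lemma 5.2, applied in $\mathbb Z\bar L/I$, gives a nonempty $S$ with $D_F(c_S)\notin I$. Lift $c_S$ to $c\in L$, and put $d=F(1)^{-1}F(c)\notin P$.

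By (5.2) and (5.3), there are $b_0,b_1\in B_d$ such that $F([b_0,z])$ and $F(c[b_1,z])$ both lie in $\mathcal D$. They have disjoint images by (∗∗). This contradicts Lemma 2.3. ∎

**Proof of Theorem B(1).** Suppose a finitely generated $G\le K_0$ is not hyperabelian. By Proposition 5.4 with $L=G'$, the group $G'$ contains a finitely generated subgroup that is not hyperabelian. Iterating this contradicts Corollary 4.3.

So all finitely generated subgroups of $K_0$ are hyperabelian. Proposition 5.4 with $G=K$ and $L=K_0$, together with Corollary 4.2, finishes the proof. ∎

## 6. Finding ℚ

A *slim series* of $N\trianglelefteq K$ is a descending, possibly transfinite, series of normal subgroups of $K$ from $N$ to $1$. Its factors are required to be slim, and its terms at limit ordinals are intersections.

**Lemma 6.1.** *Let $N\le B$ be normal in $K$, with $B/N$ abelian, and let $(N^\beta)$ be a slim series of $N$. For each $b\in B$, the endomorphism $b-1$ is nilpotent on every factor $N^\beta/N^{\beta+1}$.*

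*Proof.* Let $\beta$ be the first index at which this fails. Apply Lemma 2.4 to $\theta=b-1$ on $N^\beta/N^{\beta+1}$, and lift the constants $c_n$ to $N^\beta$. Solve
$$x_n=c_n[x_{n+1},b]^{k_n}$$
in $K$. All $x_n$ lie in $B$, and hence all lie in $N$.

Suppose all $x_n$ lie in $N^\gamma$, where $\gamma<\beta$. In $N^\gamma/N^{\gamma+1}$ we have $x_n=k_nx_{n+1}(b-1)$, and $b-1$ is nilpotent there. So all $x_n$ lie in $N^{\gamma+1}$. By transfinite induction they all lie in $N^\beta$. Their images then solve the system from Lemma 2.4, a contradiction. ∎

**Lemma 6.2.** *Let $K$ act on a slim group $W$. Suppose that $U\trianglelefteq K$ acts faithfully, and that $u-1$ is nilpotent on $W$ for each $u\in U$. Then $U$ has a slim series.*

*Proof.* Starting with $U$, repeatedly take the intersection of the kernels of all homomorphisms to slim groups. This gives a transfinite series of characteristic subgroups with slim factors. Replace $U$ by the last term. Then $U$ has no nontrivial slim quotient, so $U/U'$ is divisible modulo torsion. We must show that $U=1$.

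Suppose $U\neq1$. Let $U_q\trianglelefteq K$ be the kernel of the action of $U$ on $W/qW$. Then $\bigcap_qU_q=1$. The finite expansion $u^k=\sum_j\binom kj(u-1)^j$ shows that each $u\in U$ has a positive power in $U_q$. It also shows that $u^k$ is an ordinary polynomial in $k\in\mathbb Z$, with coefficients in $\operatorname{End}(W)\otimes\mathbb Q$.

Let $\mathcal D$ consist of the one-variable polynomials over $U$ that are nonconstant on $U$.

*Claim. For $F\in\mathcal D$, $c\in U$ and $q\ge1$, there are $c'\in cU_q$ and $b\in U_q$ with $F(c'[b,z])\in\mathcal D$.*

Suppose not. Then for all $u,v,z\in U$ we have
$$F(cu^k[v^l,z])=F(cu^k)$$
whenever $u^k,v^l\in U_q$. Both sides are ordinary polynomials in $(k,l)$, so equality holds for all $k,l$. Thus $F$ is constant on the cosets of $U'$ in $U$.

Choose $u$ with $F(u)\neq F(1)$. The polynomial $k\mapsto F(u^k)$ has degree $e\ge1$. Let $\Delta\in\operatorname{End}(W)\setminus\{0\}$ be its $e$th finite difference.

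For each $s\ge1$ there are $v\in U$ and $m\ge1$ with $v^{sm}\equiv u^m\pmod{U'}$. So $F(u^k)=F(v^{sk})$ for all $k\in m\mathbb Z$, and hence for all $k$. Taking $e$th differences gives $\Delta\in s^e\operatorname{End}(W)$. Since $s$ is arbitrary and $W$ is slim, $\Delta=0$. This contradiction proves the claim.

For $F\in\mathcal D$, choose $c_0,c_1\in U$ and $q$ with $F(c_0)U_q\ne F(c_1)U_q$. The claim gives two refinements in $\mathcal D$ whose images lie in these two cosets. This contradicts Lemma 2.3. ∎

**Proof of Theorem B(2).** Assume that $K$ is torsion-free and does not contain $\mathbb Q$. By Theorem B(1) and Lemma 5.1, there is $E\trianglelefteq K$, of class at most $2$ and contained in $K_0$, such that $K_0/E$ acts faithfully on $W=V(E)$. The group $Z(E)$ is slim, and $E/Z(E)$ embeds in $\operatorname{Hom}(E,Z(E))$. So $W$ is slim.

Take an ascending series $(N_\alpha)$ of normal subgroups of $K$ from $N_0=E$ to $K_0$, with abelian factors. We show by induction that $N_\lambda/E$ has a slim series in $K/E$.

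Let $\lambda>0$ and $b\in N_\lambda$. Then $b\in N_{\alpha+1}$ for some $\alpha<\lambda$. By induction, $N_\alpha$ has a slim series ending in $E\ge Z(E)\ge1$. Lemma 6.1 shows that $b-1$ is nilpotent on $W$. Lemma 6.2, applied to $N_\lambda/E\trianglelefteq K/E$, completes the induction step.

Thus $K_0$ has a slim series. If $K_0\neq1$, it has a nontrivial slim quotient. Apply Lemma 2.4 to this quotient with $\theta$ the identity, and lift the constants to $K_0$. Solve $x_n=c_nx_{n+1}^{k_n}$ in $K$.

In every finite quotient of $K$, the $c_n$ are trivial. Since $n!$ divides $k_n$, the $x_n$ are trivial there too. So all $x_n$ lie in $K_0$, contradicting the choice of the system. Hence $K_0=1$. Then $K$ is locally finite and torsion-free, so $K=1$. ∎

## 7. Proofs of the main consequences

**Proof of Theorem A.** By (1.1) and [CV], each of the five properties implies that $\Gamma$ is torsion-free and does not contain $\mathbb Q$.

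Conversely, suppose $\Gamma$ is countable and satisfies these two conditions. By Theorem B(2), the group $K$ in either part of Lemma 2.1 is trivial. So $\Gamma$ is n-slender and cm-slender. The other three properties follow from (1.1). ∎

**Proof of Corollary C.** Take $K$ from Lemma 2.1(b). The subgroup $\varphi^{-1}(K)$ is open and normal, and Theorem B(1) applies to its image.

An infinite simple group has no proper subgroup of finite index and is not hyperabelian. So it cannot equal $K$. If $\varphi(G)$ is infinite and simple, it follows that $K=1$. ∎

**Proof of Corollary D.** Every countable quotient $K$ of $G$ is limit-closed:

- For a compact group, this follows from compactness.
- For an ultraproduct, apply Lemma 2.1(b) to the product of the factors with their discrete topologies. Every identity neighbourhood maps onto the ultraproduct.
- The Griffiths group is a quotient of $\mathbb H$ in which all letters are trivial [BZ, Theorem 3.4]. So every $\mathbb H^n$ maps onto it, and Lemma 2.1(a) applies.

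If $K$ is finitely generated, then $K/K_0$ is finite. So $K_0$ is finitely generated and hyperabelian, and it has no proper subgroup of finite index. A nontrivial finitely generated hyperabelian group has a simple quotient, which must be finite cyclic. Hence $K_0=1$ and $K$ is finite.

Finally, the finitary symmetric group on $\mathbb N$ has the finitary alternating group as an infinite nonabelian chief factor. Proposition 3.1 excludes it. ∎
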